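\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Def}[equation]{Definition}
\newcommand{\bA}{{\bf A}}\newcommand{\bG}{{\bf G}}\newcommand{\bH}{{\bf H}}
\newcommand{\bM}{{\bf M}}\newcommand{\bN}{{\bf N}}\newcommand{\bP}{{\bf P}}
\newcommand{\bQ}{{\bf Q}}\newcommand{\bV}{{\bf V}}\newcommand{\bZ}{{\bf Z}}
\newcommand{\C}{\mathbb C}\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}\newcommand{\cW}{\mathcal W}
\newcommand{\vol}{\operatorname{vol}}\newcommand{\Ht}{\operatorname{Ht}}

\begin{document}

\title[Exact counting of $S$-integral points]{Exact counting of $S$-integral points on symmetric varieties over function fields}
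\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the height zeta function of the $S$-integral points of a symmetric variety $\bH\backslash\bG$ over a global function field of odd characteristic is rational. The group $\bH$ may have non-trivial characters. When $\bG$ is a product of special linear groups, the reciprocal poles are Weil numbers.

As a consequence, the counting and equidistribution theorems of Benoist and Oh hold over these fields with a power saving.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General overview}
How many $S$-integral points of height at most $T$ lie on a symmetric variety $\bH\backslash\bG$? For ordinary integral points, the leading term was found by Duke, Rudnick and Sarnak \cite{DRS} and by Eskin and McMullen \cite{EM}. Benoist and Oh \cite{BO} treated $S$-integral points over any global field of characteristic not $2$, assuming that $\bH^0$ has no non-trivial rational character. Over number fields they saved a power of $T$ in the error term. Over function fields they obtained the leading term only, one obstacle being that Denef's theorem on $p$-adic integrals \cite{Den} is not known there.

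Chen and Liu \cite{CL} have since expressed this leading term through local densities. Error terms in positive characteristic are available in special situations, such as lattices acting on trees \cite{BPP} and the counting of primitive vectors and sublattices \cite{HP}.

We show that over a function field the counting function obeys an \emph{exact} formula: it is eventually a finite sum of polynomials times exponentials. This needs no assumption on the characters of $\bH$, and it holds for the orbits of every $S$-arithmetic group, congruence or not. The power saving follows, and so does the existence of an exact order of magnitude for the error.

The local input is the wavefront argument of \cite{EM,BO}, based on the polar decomposition of \cite{BO2}. As in Denef's work, the summations are handled by Presburger arithmetic, but no resolution of singularities is needed. The main difficulty is global, and comes from the cusps of the arithmetic quotient. We compute the counting function exactly in the cusps, and combine this with the rationality of Eisenstein series. The latter is due to Harder and Morris for congruence subgroups (\cite{Ha2,Mo}; see also \cite{MW,BL}). Rational zeta functions of other kinds are attached to quotients of buildings in \cite{DKM,HK}.

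\subsection{Main results}
Let $K$ be a global function field of odd characteristic $p$ with constant field $\mathbb F_q$. Let $S$ be a non-empty finite set of places and $\cO_S$ the ring of $S$-integers. For a $K$-variety $\bf W$ we put $W_S=\prod_{v\in S}{\bf W}(K_v)$. Our set-up is the following.

\begin{quotation}
$\bG$ is a connected semisimple $K$-group acting linearly, on the right, on a vector space $\bV$. The vector $z_0\in\bV(K)$ is non-zero, its orbit $\bZ\simeq\bH\backslash\bG$ is closed, and its stabilizer $\bH$ is smooth with $\bH^0=(\bG^\sigma)^0$ for a $K$-involution $\sigma$. Finally, $\Gamma\subset\bG(K)$ is an $S$-arithmetic subgroup.
\end{quotation}

For $v\in S$, let $\|\cdot\|_v$ be the max norm in some basis of $\bV(K_v)$. The height $\Ht(z)=\prod_{v\in S}\|z\|_v$ is a proper function on $Z_S$ with values in $q^\Z$.

Throughout, $\cL$ is a $\Gamma$-invariant subset of $\bZ(K)$ contained in a finitely generated $\cO_S$-submodule of $\bV(K)$. The main cases are $\cL=\bZ(\cO_S)$ and $\cL=z_0\Gamma$. We set $N_\cL(T)=\#\{z\in\cL:\Ht(z)\le T\}$.

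\subsubsection*{\bf Exact counting}

\begin{Thm}\label{rat}
The series $\sum_{z\in\cL}\Ht(z)^{-s}$ is a rational function of $q^{-s}$. Thus there are distinct $\alpha_1,\dots,\alpha_k\in\C^*$ and non-zero polynomials $P_i$ such that
\begin{equation}\label{exact}
N_\cL(q^n)=\sum_{i=1}^kP_i(n)\,\alpha_i^n\qquad\text{for all large }n.
\end{equation}
More generally, $\sum_{z\in\cL}\prod_{v\in S}u_v^{\log_q\|z\|_v}$ is a rational function of the variables $u_v$.
\end{Thm}

One naturally asks for a Riemann hypothesis. By a \emph{Weil number} we mean an algebraic number all of whose complex conjugates have modulus $q^w$, for one and the same $w\in\mathbb Q$.

\begin{Thm}\label{rh}
Suppose that $\bG$ is a product of groups $\operatorname{Res}_{L/K}{\bf SL}_n$, with $L/K$ finite separable, and that $\Gamma$ is a congruence subgroup. Then every $\alpha_i$ in \eqref{exact} is a Weil number.
\end{Thm}

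We expect this for congruence subgroups of every $\bG$, but do not prove it. Our method would require the Hecke eigenvalues of cusp forms to be sums of Weil numbers, which is part of the Ramanujan--Arthur conjecture (see \cite{GLR}).

\subsubsection*{\bf Effective counting and equidistribution}
For the next three statements we add the hypotheses under which \cite{BO} gives the leading term:
\begin{itemize}
\item[(H)] $\bH^0$ has no non-trivial $K$-character, $z_0G_S$ is not compact, and $\Gamma G'$ is dense in $G_S$ for each non-compact closed normal subgroup $G'$.
\end{itemize}
By strong approximation, the last condition holds for congruence subgroups of a simply connected almost $K$-simple group. Give $X=\Gamma\backslash G_S$ and $Y=(\Gamma\cap H_S)\backslash H_S$ their invariant probability measures, and let $\vol$ be the quotient measure on $z_0G_S$.

\begin{Thm}\label{eff}
Assume {\rm (H)}, and let $J\subset G_S$ be a compact open subgroup. There are $\delta,C>0$ such that every compact $J$-invariant set $B\subset z_0G_S$ satisfies
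$$|\#(z_0\Gamma\cap B)-\vol(B)|\le C\vol(B)^{1-\delta}.$$
\end{Thm}

Applied to product sets, this gives equidistribution with a rate at some places of $S$ while the norm grows at the others. For the balls $B_T=\{z\in z_0G_S:\Ht(z)\le T\}$ we obtain the function field case of \cite[Theorem 1.3]{BO}, in a sharper form.

\begin{Cor}\label{balls}
Assume {\rm (H)}. There are $a\in\mathbb Q_{>0}$, $\delta>0$ and non-zero polynomials $Q_j$, $j\in\Z/d\Z$, of a common degree, such that both $N_{z_0\Gamma}(q^n)$ and $\vol(B_{q^n})$ equal
$$Q_{n\bmod d}(n)\,q^{an}+O(q^{(a-\delta)n}).$$
Either they coincide for all large $n$, or there are $a'<a$ and $b'\in\N$ with
$$0<\limsup_{n\to\infty}\frac{|N_{z_0\Gamma}(q^n)-\vol(B_{q^n})|}{n^{b'}q^{a'n}}<\infty .$$
In the situation of Theorem \ref{rh}, the exponent $a'$ is rational.
\end{Cor}

\begin{Thm}\label{trans}
Assume {\rm (H)}. For each locally constant $\psi\in C_c(X)$ there are $\kappa,C>0$ such that
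$$\Big|\int_Y\psi(yg)\,dy-\int_X\psi\,\Big|\le C\Ht(z_0g)^{-\kappa}\qquad(g\in G_S).$$
\end{Thm}

We do not claim that $\delta$ is independent of $J$, or $\kappa$ of $\psi$.

\subsubsection*{\bf Examples}
Let $c\in\mathbb F_q[t]$ be non-zero, and let $f$ be
\begin{itemize}
\item[(A)] a non-degenerate quadratic form over $\mathbb F_q[t]$ in at least three variables, or
\item[(B)] the determinant, on all square matrices or on the symmetric ones, or
\item[(C)] the Pfaffian, on alternating matrices.
\end{itemize}
The number of polynomial solutions of $f(x)=c$ of degree at most $n$ then satisfies a linear recurrence in $n$. In cases (B) and (C) its characteristic roots are Weil numbers. Case (A) includes the ternary quadrics whose stabilizer is a split torus, which are excluded in \cite{BO}.

Theorem \ref{rat} does not extend to all closed orbits. Section \ref{sec:ex} gives an orbit of $\mathrm{SL}_2(\mathbb F_q[t])$ with finite stabilizer whose zeta function is irrational.

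\subsection{Guideline}
Section \ref{sec:con} introduces a class of functions on $\Z^r$ that is stable under summation. In section \ref{sec:wave} we parametrize the orbits of a compact open subgroup on $Z_S$. By the wavefront property, the number of points of $\cL$ in such an orbit is a scalar product on $X$ of a fixed counting function with a Hecke translate of a test function. The first factor is computed in section \ref{sec:cusp}, and the second in sections \ref{sec:eis} and \ref{sec:mix}. The results above are deduced in sections \ref{sec:count} and \ref{sec:pure}.

For $v\in S$ we fix the inverse $\varpi_v$ of a uniformizer, so that $|\varpi_v|_v>1$.

\section{Constructible functions}\label{sec:con}

A subset $n_0+\N e_1+\dots+\N e_k$ of $\Z^r$ with linearly independent $e_i$ is called \emph{simple}. A finite union of simple sets is called \emph{semilinear}, and the union can then be made disjoint. The semilinear sets are exactly the sets definable by first order formulas in $(\Z,+,\le)$. They are also the Boolean combinations of rational half-spaces and congruence classes \cite{GS,ES}.

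A semilinear equivalence relation has a semilinear set of representatives: in each class, take the lexicographically first element of least $\ell^1$-norm. A disjoint union of finitely many semilinear sets will be viewed as a semilinear set.

The letter $\cW$ denotes a subgroup of $\C^*$ which contains $q$ and all roots of its own elements. The smallest one is denoted $\cW_0$. The Weil numbers form another.

\begin{Def}
A function on $\Z^r$ is $\cW$-constructible if it is a finite sum of products ${\bf 1}_E\,P\,\chi$, where $E$ is semilinear, $P$ is a complex polynomial and $\chi:\Z^r\to\cW$ is a character. For $\cW=\C^*$ we just say constructible.
\end{Def}

Functions on semilinear sets are extended by zero. On each member of a suitable finite partition into simple sets, a constructible function is an exponential polynomial. So if a $\cW$-constructible function is supported in a translate of $\N^r$, its generating series is rational, with denominator a product of factors $1-cu^e$, $c\in\cW$. The next lemma is standard in $p$-adic integration \cite{Den}.

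\begin{Lem}\label{sum}
Let $f$ be $\cW$-constructible on $\Z^r\times\Z^s$, with $f(n,\cdot)$ finitely supported for each $n$. Then $n\mapsto\sum_mf(n,m)$ is $\cW$-constructible.
\end{Lem}

\begin{proof}
We may take $s=1$. Pass to congruence classes in $(n,m)$, rescale, and split the range of $n$ into finitely many semilinear sets. The $m$-line is then cut into intervals whose endpoints are affine in $n$, and on each of them $f$ is a fixed exponential polynomial. On an unbounded interval $f$ vanishes, having finite support. On a bounded one, use that $m^kc^m$ has a discrete primitive $P(m)c^m$.
\end{proof}

\begin{Lem}\label{decay}
A constructible function which tends to $0$ at infinity is $O(e^{-\kappa|n|})$ for some $\kappa>0$.
\end{Lem}

\begin{proof}
We may assume that it is an exponential polynomial on $\N^k$. Its translates span a finite dimensional space of functions tending to $0$. The $k$ commuting shifts therefore have spectral radius less than $1$ on this space.
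\end{proof}

For a lattice $\Lambda$, we write $t^\nu$ ($\nu\in\Lambda$) for the basis of the group ring $\C[\Lambda]$.

\begin{Lem}\label{rec}
Let $T_1,\dots,T_r$ be commuting endomorphisms of a $\C[\Lambda]$-module. Suppose that for each $i$ some product of operators $T_i^d-ct^\nu$, with $d\ge1$, $c\in\cW\cup\{0\}$, $\nu\in\Lambda$, is zero. Then
$$T^m=\sum_j\sum_\nu c_j(m,\nu)\,t^\nu\,T^j\qquad(m\in\N^r),$$
where $j$ runs over a finite subset of $\N^r$, and each $c_j$ is $\cW$-constructible and finitely supported in $\nu$ for fixed $m$.
\end{Lem}

\begin{proof}
Multiply $\sum_mT^mz^m$ by all the corresponding factors $1-ct^\nu z_i^d$. The result is a polynomial in $z$ with coefficients in $\C[\Lambda][T]$. Divide by these factors again, expand their inverses as geometric series, and apply Lemma \ref{sum}.
\end{proof}

\begin{Lem}\label{val}
Let $k=K_v$ and $\varpi=\varpi_v$. Let $\varphi$ be a $k$-morphism from an open subset $\bf O$ of $\mathbb G_m^r$ to a variety $\bf W$, and let $\Omega\subset{\bf W}(k)$ be compact open. Then $\{n\in\Z^r:\varpi^n\in{\bf O},\ \varphi(\varpi^n)\in\Omega\}$ is semilinear.
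\end{Lem}

\begin{proof}
Cover $\Omega$ by finitely many balls in affine charts. The condition becomes a Boolean combination of inequalities $|f(\varpi^n)|\le|f'(\varpi^n)|$ between Laurent polynomials. It suffices to show that, on each piece of a finite semilinear partition, $f(\varpi^n)=\sum c_j\varpi^{\ell_j(n)}$ vanishes or has a valuation affine in $n$.

We use induction on the number of terms. Where the terms have distinct valuations, the smallest one is the valuation of the sum. Where two valuations agree, the corresponding $\ell_j-\ell_{j'}$ is constant, and the two terms merge into one.
\end{proof}

\section{The wavefront property and cells}\label{sec:wave}

We first work at one place, with $k=K_v$, $\varpi=\varpi_v$ and $G=\bG(k)$. The $G$-orbits in $\bZ(k)$ are open and have unimodular stabilizers. Fix an invariant measure $\mu_Z$ of full support.

\begin{Def}
A sector consists of a point $z\in\bZ(k)$, a parabolic $k$-subgroup with Levi decomposition $\bP=\bM\bN$, and central $k$-cocharacters $\beta_1,\dots,\beta_r$ of $\bM$, such that
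\begin{enumerate}
\item the orbit map $\bP\to\bZ$ at $z$ is smooth, and the stabilizer of $z$ in $\bP$ lies in $\bM$;
\item the weights of each $\beta_i$ on $\operatorname{Lie}\bN$ are non-negative.
\end{enumerate}
We put $b_i=\beta_i(\varpi)$ and $b^m=\prod b_i^{m_i}$ for $m\in\N^r$.
\end{Def}

By (1), the action map $z\bM\times\bN\to\bZ$ is an open immersion. Symmetry enters the proof of Theorem \ref{rat} only through the following statement.

\begin{Prop}\label{polar}
For each compact open subgroup $J\subset G$, there are finitely many sectors such that the sets $zb^mJ$ cover $\bZ(k)$.
\end{Prop}

\begin{proof}
An involution of a semisimple group is determined by the identity component of its fixed group \cite[\S1]{HW}. Hence $\sigma(h)h^{-1}$ is central for $h\in\bH(\bar k)$. For the same reason, the conjugate of $\sigma$ attached to any point of $\bZ(k)$ is defined over $k$. The center of $\bG(\bar k)$ and the component group of $\bG^\sigma$ have order prime to $p$, hence so does $\bH/\bH^0$. As $\bH^0$ is reductive, $H^1(k,\bH)$ is finite \cite[III.4.3]{Se1}. So $\bZ(k)$ has finitely many $G$-orbits, and after changing $z_0$ and $\sigma$ it is enough to cover $z_0G$.

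By \cite[Theorem 1.1]{BO2}, there are a compact set $\Omega\subset G$ and finitely many $k$-split tori $\bA$, on which $\sigma$ is the inversion, such that the sets $z_0\bA(k)\Omega$ cover $z_0G$. Enlarging $\Omega$, we may replace $\bA(k)$ by $\{\beta(\varpi):\beta\in X_*(\bA)\}$.

The roots of $\bA$ cut $X_*(\bA)$ into finitely many closed chambers. Each of them is a monoid with finitely many generators $\beta_i$. It defines a parabolic subgroup $\bP=\bM\bN$ opposite to $\sigma(\bP)$, where $\bM$ is the centralizer of $\bA$. For $\xi\in\operatorname{Lie}\sigma(\bN)$ we have $\xi+\sigma\xi\in\operatorname{Lie}\bH$. Thus $\operatorname{Lie}\bH+\operatorname{Lie}\bP=\operatorname{Lie}\bG$, and the orbit map is smooth. If $h\in\bH\cap\bP$, then $\sigma(h)\in\bP$, so $h\in\bP\cap\sigma(\bP)=\bM$. We thus get sectors at $z_0$.

Finally, cover $\Omega$ by finitely many cosets $gJ$ and transport the sectors by these $g$, using $z_0b^mg=(z_0g)(g^{-1}b^mg)$.
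\end{proof}

Fix a sector. A cocharacter $\beta$ defines a parabolic subgroup $L_\beta N_\beta$ of $G$, with $\beta$ central in $L_\beta$ and of positive weights on $N_\beta$. Call a compact open subgroup $U$ \emph{good} if, for every central $k$-cocharacter $\beta$ of $\bM$ and $b=\beta(\varpi)$,
\begin{gather*}
U=(U\cap N_{-\beta})(U\cap L_\beta)(U\cap N_\beta),\\
b^{-1}(U\cap N_\beta)b\subset U,\qquad b(U\cap N_{-\beta})b^{-1}\subset U .
\end{gather*}
Write $U_P$, $U_M$, $U_N$, $U_{\bar N}$ for the intersections of $U$ with $\bP$, $\bM$, $\bN$ and the opposite of $\bN$. Let $\delta_P$ be the modulus of conjugation on $\bN(k)$.

\begin{Lem}\label{wave}
There are arbitrarily small good subgroups $U$ such that, for all $m\in\N^r$,
$$zUb^m\subset zb^mU=zb^mU_P,\qquad \mu_Z(zb^mU)=\delta_P(b^m)\,\mu_Z(zU).$$
\end{Lem}

\begin{proof}
Embed $\bG$ in a general linear group so that the split center of $\bM$ is diagonal. The intersections $U_n$ of $G$ with the principal congruence subgroups are good for large $n$. The orbit map $\bP(k)\to\bZ(k)$ has an analytic local section at $z$. Hence there is $c$ with $zU_{n+c}\subset z(U_n)_P$ for all large $n$.

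Choose $d=\beta(\varpi)$, with $\beta$ central in $\bM$ and of large weights on $\bN$, such that $d(U_n)_{\bar N}d^{-1}\subset U_{n+c}$ for all $n$. The group $U=dU_nd^{-1}$ is good, it is small for large $n$, and $U_P\supset(U_n)_P$. Therefore $zU=zU_{\bar N}U_P=zU_P$.

Put $b=b^m$. We get $zUb=zU_Pb\subset zbU_P$, and then $zbU=zbU_{\bar N}U_P\subset zUbU_P\subset zbU_P$. Lastly, $U_P$ has index $\delta_P(b)$ in $bU_Pb^{-1}$, and $z$ has the same stabilizer in both groups. This gives the volume.
\end{proof}

A sector of $Z_S$ is a product of local sectors. Its list $b_1,\dots,b_r$ is the union of the local lists. Its groups $U$, like the measure $\mu_Z$, are products over $v\in S$.

\begin{Prop}\label{cells}
Let $J=\prod J_v\subset G_S$ be a compact open subgroup. There are a semilinear set $\mathcal M$ and a bijection $m\mapsto y_mJ$ from $\mathcal M$ onto $Z_S/J$ such that:
\begin{enumerate}
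\item $\mathcal M$ is a finite disjoint union of semilinear subsets of various $\N^r$, on each of which $y_m=zb^m$ for a sector;
\item each function $m\mapsto\log_q\|y_m\|_v$ has a semilinear graph;
\item $m\mapsto\mu_Z(y_mJ)$ is $\cW_0$-constructible.
\end{enumerate}
\end{Prop}

\begin{proof}
We may work at one place. Take the sectors of Proposition \ref{polar}, and for each a group $U\subset J$ as in Lemma \ref{wave}. On the open set $z\bP\simeq z\bM\times\bN$, write $y=\ell(y)u(y)$. Then $y\in zb^mU$ if and only if
$$y\in z\bP,\qquad \ell(y)b^{-m}\in zU_M,\qquad u(y)\in U_N .$$
The set $zU_M$ is compact and open in $(z\bM)(k)$. So, for a second sector and a fixed $g\in G$, Lemma \ref{val} shows that the condition $z'b'^{m'}g\in zb^mU$ is semilinear in $(m,m')$.

Letting $g$ run over $J/U$, we see that the relation $z'b'^{m'}J=zb^mJ$ is semilinear. Let $\mathcal M$ be a semilinear set of representatives. For (2), apply Lemma \ref{val} to $\varpi^{-n}zb^m$ and the unit sphere. For (3), combine Lemma \ref{wave} with
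$$\mu_Z(yJ)=\frac{[J:U]\;\mu_Z(yU)}{\#\{g\in J/U:\ yg\in yU\}},$$
where for $y=zb^m$ the denominator has semilinear level sets.
\end{proof}

\section{Counting in the cusps}\label{sec:cusp}

For a $K$-cocharacter $\lambda$, put $a_\lambda=(\lambda(\varpi_v))_{v\in S}$.

Let $\bA\subset\bG$ be a $K$-split torus, $\Sigma$ a finite set of non-trivial characters of $\bA$ containing the roots, and $R>0$. A \emph{deep chamber} is a non-empty set of $\lambda\in X_*(\bA)$ obtained by requiring $|\langle\chi,\lambda\rangle|>R$, with a prescribed sign, for each $\chi\in\Sigma$. The complement of the deep chambers is a finite union of cosets of lattices $X_*(\bA')$ with $\dim\bA'<\dim\bA$.

A deep chamber defines a parabolic $K$-subgroup. Its Levi factor is the centralizer of $\bA$, and the roots in its unipotent radical $\bN$ are positive on the chamber. The group $\Gamma\cap N_S$ is cocompact in $N_S$. Hence, given an open subgroup $N_0\subset N_S$, we have for $R$ large
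\begin{equation}\label{deep}
N_S=(\Gamma\cap N_S)\,a_\lambda N_0a_\lambda^{-1}\qquad\text{for all $\lambda$ in the chamber.}
\end{equation}

For a compact open set $\Omega\subset Z_S$, define a function on $X=\Gamma\backslash G_S$ by
$$\theta_\Omega(\Gamma g)=\#\{y\in\cL:\ yg\in\Omega\}.$$
The next result holds for any closed orbit $\bZ$ with smooth stabilizer.

\begin{Prop}\label{theta}
Let $g\in G_S$. On each piece of a finite semilinear partition of $X_*(\bA)$, the function $\lambda\mapsto\theta_\Omega(\Gamma a_\lambda g)$ is a finite, possibly empty, sum $\sum c_iq^{\ell_i(\lambda)}$, where $c_i>0$ and the $\ell_i$ are rational linear forms.
\end{Prop}

\begin{proof}
Changing $\Omega$, we may take $g=1$. Let $\Sigma$ also contain the non-zero weights of $\bV$. By induction on $\dim\bA$, it suffices to treat one deep chamber, with $R$ as large as we wish. Write $\bV=\bV^-\oplus\bV^0\oplus\bV^+$, where $a=a_\lambda$ contracts the first summand, fixes the second and expands the third.

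The three projections of $\cL$ lie in discrete subgroups of $V_S$. Let $y\in\cL$ with $ya\in\Omega$. Its component in $V_S^+$ is small, hence zero. Its component $y_0\in\bV^0(K)$ lies in a finite set independent of $\lambda$. Moreover $y_0=\lim ya^n$ belongs to $\bZ(K)$. Fix $y_0$ and put $W=Z_S\cap(y_0+V_S^-)$.

We claim that $W=y_0N_S$. The inclusion $\supset$ is clear. Let $w\in W$. Since $wa^n\to y_0$ and the orbit maps are open, for some $n$ we can write $wa^n=y_0\bar ulu$. Here $u\in N_S$, $\bar u$ is in the opposite group, and $l$ centralizes $\bA$. Put $w'=y_0\bar ul=wa^nu^{-1}$. As $j\to+\infty$, the second expression gives $w'a^j\to y_0$ and the first gives $w'a^{-j}\to y_0l$. So $w'$ has a bounded $a^\Z$-orbit. Hence $w'\in V_S^0$, and $w'=y_0$. Thus $w=y_0a^nua^{-n}$, which proves the claim.

Choose an open subgroup $N_0\subset N_S$ preserving $\Omega$. By \eqref{deep}, the number $\#(\cL u\cap W\cap\Omega a^{-1})$ does not depend on $u\in N_S$. It is therefore equal to its mean over $(\Gamma\cap N_S)\backslash N_S$. This mean is $\eta((W\cap\Omega)a^{-1})$, where $\eta$ is the mean of the counting measures of the sets $\cL u\cap W$.

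Now $\eta$ is an invariant Radon measure on the homogeneous space $W$ of $N_S$, and we may assume $\eta\ne0$. Such a measure is unique up to a scalar. Hence
$$\#(\cL\cap W\cap\Omega a_\lambda^{-1})=\Delta(\lambda)\,\eta(W\cap\Omega)$$
for a character $\Delta$ of $X_*(\bA)$. Taking $N_0$ compact, we have $\Delta(\lambda)=\eta(y_0aN_0a^{-1})/\eta(y_0N_0)$. This is a power of $p$, because $N_0$ is a pro-$p$ group. It remains to sum over $y_0$.
\end{proof}

Reduction theory \cite{Ha1,Sp} gives $G_S=\Gamma\,\Xi\,\{a_\lambda\}\,C$. Here $\Xi\subset\bG(K)$ is finite, $C$ is compact, and $\lambda$ runs over the dominant cocharacters of a maximal $K$-split torus. Proposition \ref{theta} turns this covering into a parametrization.

\begin{Cor}\label{param}
Let $U\subset G_S$ be a compact open subgroup and $\mu_X$ an invariant measure on $X$. There is a bijection $\lambda\mapsto x_\lambda U$ from a semilinear set onto $X/U$ such that $\mu_X(x_\lambda U)$ is $\cW_0$-constructible. On each of finitely many semilinear pieces it has the form $x_\lambda=\Gamma a_\lambda g$, with $g$ fixed and $\lambda$ a cocharacter of a fixed $K$-split torus.
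\end{Cor}

\begin{proof}
Conjugating the torus by $\Xi$, we cover $X/U$ by finitely many families $\Gamma a_\lambda gU$. Two members $\Gamma a_\lambda gU$ and $\Gamma a_{\lambda'}g'U$ coincide exactly when
$$n(\lambda',\lambda)=\#\{\gamma\in\Gamma:\ a_{\lambda'}^{-1}\gamma a_\lambda\in g'Ug^{-1}\}$$
is non-zero. Apply Proposition \ref{theta} to $\bG\times\bG$ acting on $\bG$, viewed in a space of matrices, with $\cL=\Gamma$. It shows that this relation is semilinear. We take semilinear representatives.

Within one family, $\mu_X(x_\lambda U)$ is proportional to $1/n(\lambda,\lambda)$. Run the proof of Proposition \ref{theta} for the diagonally embedded torus and its subtori. Each $y_0$ centralizes the torus, and $W=y_0N_S$ with $\bN\subset\bG$. So $\Delta$ is the modulus of conjugation on $N_S$, independently of $y_0$. On each piece $n(\lambda,\lambda)$ is therefore a single term $cq^{\ell(\lambda)}$, and so is its inverse.
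\end{proof}

\section{Eisenstein sums}\label{sec:eis}

In this section and the next, $\bG$ may be any connected reductive $K$-group. All functions are right invariant under a fixed compact open subgroup $U\subset G_S$, and parabolic subgroups are defined over $K$. Our aim is Proposition \ref{eis}. For congruence subgroups it follows from \cite[IV.1]{MW}. We give a proof for every $\Gamma$, following the classical reduction to rank one.

Let $\bP$ be parabolic, with unipotent radical $\bN$. Put $\Gamma_P=\Gamma\cap\bP$ and $X_P=\Gamma_PN_S\backslash G_S$. Let $\Lambda_P$ be the lattice of central $K$-cocharacters of $\bP/\bN$, and $\mathfrak a_P=\Lambda_P\otimes\mathbb R$. Conjugate parabolic subgroups have canonically isomorphic lattices. The ring $\C[\Lambda_P]$ acts on functions on $X_P$ by
$$(t^\nu f)(x)=\delta_P(a_\nu)^{1/2}f(a_\nu^{-1}x),$$
where $\delta_P$ is the modulus of conjugation on $N_S$.

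Choose representatives $g_i$ of $P_S\backslash G_S/U$. For $x\in p'g_iU$ with $p'\in P_S$, define $d_P(x)\in\mathfrak a_P$ by
$$\prod_{v\in S}|\chi(p')|_v=\prod_{v\in S}|\varpi_v|_v^{\langle\chi,d_P(x)\rangle}\quad\text{for all $K$-characters $\chi$ of $\bP$.}$$
Then $d_P$ maps $X_P$ into a lattice, and $d_P(a_\nu x)=\nu+d_P(x)$.

Let $\bP\subset\bQ$. The \emph{constant term} of a function $\phi$ on $X_Q$ is the mean $\phi_P(g)$ of $\phi(ug)$ over $u\in(\Gamma\cap N_S)\backslash N_S$. Up to a positive factor, its adjoint is
$$E^Q:C_c(X_P)\to C_c(X_Q),\qquad E^Qf(g)=\sum_{\gamma\in\Gamma_P\backslash\Gamma_Q}f(\gamma g).$$
We write $E=E^G$. A function $\phi$ on $X_Q$ is \emph{cuspidal} if $\phi_P=0$ for all $\bP\subsetneq\bQ$. Let $\cC_Q$ be the space of cuspidal functions of compact support.

If $\bP$ is maximal in $\bQ$, then $\mathfrak a_P=\mathfrak a_Q\oplus\mathbb R\alpha_P$. Here $\alpha_P\in\Lambda_P$ is the primitive element which is killed by the characters of $\bQ$ and has $\delta_P(a_{\alpha_P})>1$. Let $h$ be the $\alpha_P$-coordinate of $d_P$. These $\bP$ form finitely many $\Gamma_Q$-classes, and we fix a set $\mathcal P_Q$ of representatives.

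We need two standard consequences of reduction theory (compare \cite[I.2]{MW}).
\begin{itemize}
\item[(R1)] If $\chi$ is a dominant character of $\bP$ and $C\subset G_S$ is compact, then $\langle\chi,d_P\rangle$ is bounded above on $\Gamma C$.
\item[(R2)] In each level set of $d_Q$, every point $x$ outside some compact set has a lift $x'\in X_P$, for some $\bP\in\mathcal P_Q$, such that $h(x')\ge0$ and $\phi(x)=\phi_P(x')$ for all $\phi$.
\end{itemize}
The first holds because heights are bounded below on the $\Gamma$-orbit of a rational extreme weight vector. For the second, write $x=\xi a_\lambda c$ by reduction theory for the Levi quotient of $\bQ$. If $x$ is far out, some simple root of that quotient is large on $\lambda$. One takes the corresponding maximal parabolic subgroup and argues as in \eqref{deep}.

\begin{Lem}\label{span}
Each $\cC_P$ is a free $\C[\Lambda_P]$-module of finite rank, and the spaces $E(\cC_P)$ span $C_c(X)^U$.
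\end{Lem}

\begin{proof}
Restriction to a level set of $d_P$ preserves cuspidality. By (R2), the cuspidal functions on a level set are supported in a fixed compact set, so they form a finite dimensional space. The group $\Lambda_P$ permutes the level sets freely, with finitely many orbits. This gives the first assertion.

A non-zero linear form on $C_c(X)^U$ is given by a function $\phi\ne0$. Choose $\bP$ minimal with $\phi_P\ne0$. Then $\phi_P$ is cuspidal. Let $f$ be the restriction of $\overline{\phi_P}$ to a level set on which it is not zero. We have $f\in\cC_P$ and $\int\phi\,Ef\ne0$.
\end{proof}

\begin{Lem}\label{const}
Let $\bP,\bP_1\subset\bQ$. For $f\in\cC_P$ we have $(E^Qf)_{P_1}=\sum_wC_wf$, where $w$ runs over a finite set of embeddings $\Lambda_{P_1}\to\Lambda_P$ and $t^\lambda C_w=C_wt^{w\lambda}$. Only those $\gamma\in\Gamma_Q$ contribute for which a Levi factor of $\gamma^{-1}\bP\gamma$ lies in a Levi factor of $\bP_1$, and this inclusion induces $w$.
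\end{Lem}

\begin{proof}
Let $\bN_1$ be the unipotent radical of $\bP_1$. Unfolding gives a sum, over $\gamma\in\Gamma_P\backslash\Gamma_Q/(\Gamma\cap\bN_1)$, of the integrals of $f(\gamma ug)$ over $(\Gamma\cap\bP'\cap\bN_1)\backslash N_{1,S}$, where $\bP'=\gamma^{-1}\bP\gamma$. Choose a maximal split torus in $\bP'\cap\bP_1$. It gives Levi decompositions $\bM'\bN'$ and $\bM_1\bN_1$.

If $\bM'\cap\bN_1\ne1$, the inner integral over $\bP'\cap\bN_1$ is a proper constant term of $f(\gamma\,\cdot)$, and vanishes. Otherwise $\bM'\subset\bM_1$, and the term is a constant times
$$\int_{(N'\cap N_1)_S\backslash N_{1,S}}f(\gamma ug)\,du .$$
For $\lambda\in\Lambda_{P_1}$, conjugation by $a_\lambda$ has modulus $(\delta_{P_1}/\delta_{P'})(a_\lambda)^{1/2}$ on this quotient. This gives the commutation rule. The embedding $w$ depends only on the Bruhat cell of $\gamma$.
\end{proof}

\begin{Lem}\label{fe}
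Let $\bP$ be maximal in $\bQ$, and let $\bP'\subset\bQ$ be the other parabolic subgroup with a given Levi factor of $\bP$, so that $\Lambda_{P'}=\Lambda_P$. For each $f\in\cC_P$ there are a non-zero polynomial $F$, finitely many conjugates $\bP_j$ of $\bP'$, and $f_j\in\cC_{P_j}$, such that
$$E\big(t^\nu F(t^{\alpha_P})f\big)=\sum_jE(t^\nu f_j)\qquad\text{for all }\nu\in\Lambda_P .$$
On the right, $\Lambda_{P_j}$ is identified with $\Lambda_{P'}$ by conjugation.
\end{Lem}

\begin{proof}
We may assume $\bP\in\mathcal P_Q$. Put $\mathcal D=\bigoplus_{\bP_1\in\mathcal P_Q}\cC_{P_1}$, and let $\tau$ act on each summand by $t^{\alpha_{P_1}}$. By Lemma \ref{const}, the constant terms of $E^Qf$, $f\in\mathcal D$, along non-maximal proper parabolic subgroups of $\bQ$ vanish. Those along $\mathcal P_Q$ are therefore cuspidal, and they form a tuple
$$f+Bf,\qquad\text{with}\quad B\tau=\tau^{-1}B .$$
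The term $f$ comes from the conjugates equal to $\bP_1$, and $Bf$ from those opposite to $\bP_1$ in $\bQ$. By (R1), $h$ is bounded above on the support of $Bf$.

Put $\mathcal K=\ker(1+B)$. If $f\in\mathcal K$, then $E^Qf$ is cuspidal, hence orthogonal to itself. So $\mathcal K=\ker E^Q$. This space is stable under $\tau+\tau^{-1}$. Since $B=-1$ on $\mathcal K$ and $B=-\tau^{-2}$ on $\tau\mathcal K$, the sum $\mathcal K'=\mathcal K+\tau\mathcal K$ is direct. It is a $\C[\tau^{\pm1}]$-submodule of $\mathcal D$, on which $B$ acts as an involution. Hence
\begin{equation}\label{EB}
E^Qf=E^QBf\qquad(f\in\mathcal K').
\end{equation}

All these objects are graded by $d_Q$. Fix one graded piece $\mathcal D^0$. It has a finite basis $e_1,\dots,e_r$ over $\C[\tau^{\pm1}]$. Let $\mathcal D_n$ be the span of the $\tau^ke_j$ with $|k|\le n$, which has dimension $r(2n+1)$.

For $f\in\mathcal D_n$, the tuple $f+Bf$ is supported in $h\le n+O(1)$. By (R2), $E^Qf$ is determined by its restriction to a fixed compact set and by the restriction of $f+Bf$ to $h\ge0$. Thus $\dim E^Q(\mathcal D_n)\le rn+O(1)$. It follows that
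$$\dim(\mathcal K\cap\mathcal D_n)\ge rn-O(1),\qquad \dim(\mathcal K'\cap\mathcal D_{n+1})\ge2rn-O(1).$$
So $\mathcal K'\cap\mathcal D^0$ has finite codimension in $\mathcal D^0$.

The group $\Lambda_Q$ commutes with $B$ and $\tau$, and has finitely many orbits on the graded pieces. Hence $F(\tau)\mathcal D\subset\mathcal K'$ for some non-zero polynomial $F$. Let the $f_j$ be the components of $BF(\tau)f$. Apply \eqref{EB} to $t^\nu F(\tau)f$, use the commutation rule of Lemma \ref{const}, and sum over $\Gamma_Q\backslash\Gamma$.
\end{proof}

\begin{Prop}\label{eis}
Let $f\in\cC_P$ and $x\in X$, and form the series $e_{f,x}=\sum_{\nu}E(t^\nu f)(x)\,t^{-\nu}$. There is a product $D$ of binomials $1-ct^\beta$, with $\beta\in\Lambda_P$ primitive, such that $De_{f,x}\in\C[\Lambda_P]$. If the constants $c$ lie in $\cW$, then $\nu\mapsto E(t^\nu f)(x)$ is $\cW$-constructible.
\end{Prop}

\begin{proof}
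Fix a Levi factor $\bM$ of $\bP$. For each parabolic $\bP'$ with Levi factor $\bM$, let $\mathcal E_{P'}$ be the span of the series $e_{f',x}$, with $f'\in\cC_{P''}$ and $\bP''$ conjugate to $\bP'$. It is a module over $\C[\Lambda_{P'}]=\C[\Lambda_P]$. If $E(t^\nu f')(x)\ne0$, then $\nu\in d_{P''}(\Gamma x)+O(1)$. So, by (R1), each $\bP'$-dominant character is bounded above on the $\nu$ occurring in a given member of $\mathcal E_{P'}$.

The groups $\bP'$ correspond to the chambers of $\mathfrak a_P$. Lemma \ref{fe} moves a series from one chamber to an adjacent one, at the cost of a product of binomials. Following galleries, we find $D$ such that $De_{f,x}$ lies in every $\mathcal E_{P'}$. Every $K$-character of $\bM$ is dominant for some $\bP'$. Therefore $De_{f,x}$ has finite support.

Choose $\chi$ in the interior of the $\bP$-dominant cone, non-zero on each $\beta$ occurring in $D$. Multiplying $D$ by a monomial, we may assume $\langle\chi,\beta\rangle>0$ for all of them. By the bounds above, $e_{f,x}$ lies in the ring of series $\sum c_\nu t^\nu$ having finitely many terms in each half-space $\langle\chi,\nu\rangle\le n$. In this ring $D^{-1}$ is a product of geometric series. We conclude by Lemma \ref{sum}.
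\end{proof}

\section{Exact mixing}\label{sec:mix}

Let $b_1,\dots,b_r$ and a good subgroup $U\subset G_S$ be as in section \ref{sec:wave}; the point $z$ plays no role here. For a $U$-invariant function $\psi$, set
$$T^m\psi(x)=\int_U\psi(xub^m)\,du=\int_{U_{\bar N}}\psi(xub^m)\,du ,$$
with Haar probability measures. Since $U$ is good, $T^mT^{m'}=T^{m+m'}$. So $T^m=\prod T_i^{m_i}$ for commuting operators $T_i$. They act $\C[\Lambda_P]$-linearly on each $\cC_P$ and commute with $E$.

\begin{Lem}\label{hecke}
On $\cC_P$, some product of operators $T_i^d-ct^\nu$, with $d\ge1$, $c\in\C$ and $\nu\in\Lambda_P$, is zero.
\end{Lem}

\begin{proof}
Let $\bM=\bP/\bN$, and let $\Gamma_M$ be the image of $\Gamma_P$ in it. Let $\Pi$ be the representation of $M_S$ on the smooth cuspidal functions on $\Gamma_M\{a_\nu\}_{\nu\in\Lambda_P}\backslash M_S$. By (R2) it is admissible and unitary, hence a direct sum of irreducible representations $\pi$.

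Let $s$ be a character of $\Lambda_P$. Choose a character $\chi$ of $M_S$, factoring through $d_P$, with $\chi(a_\nu)=s^{-\nu}$. The map $f\mapsto f_s=\sum_\nu s^{-\nu}t^\nu f$ identifies the specialization of $\cC_P$ at $t=s$ with the $U$-fixed vectors of the normalized induced representation $I=\operatorname{Ind}_{P_S}^{G_S}(\Pi\otimes\chi)$. Only a finite set of $\pi$, independent of $\chi$, contributes.

We now use an argument of Casselman \cite{Ca}. Write $b=b_i=\beta(\varpi_v)$. On $I^U$, the operator $T_i^n$ is the mean over $b^{-n}(U\cap N_{-\beta})b^n$, followed by $b^n$. These groups exhaust $N_{-\beta}$. So the map from $I^U$ to the Jacquet module $I_{N_{-\beta}}$ carries $T_i$ to $b$, and $T_i$ is nilpotent on its kernel.

By the geometric lemma \cite[2.12]{BZ}, this Jacquet module is filtered by representations induced from conjugates of Jacquet modules of $\Pi\otimes\chi$. The non-zero eigenvalues of $T_i$ therefore have the form
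\begin{equation}\label{eigen}
q^{j/2}\,\omega\,\chi(l).
\end{equation}
Here $j\in\Z$, the element $l\in\bM(K_v)$ is a conjugate of $b$, and $\omega$ is an eigenvalue of $l$ on a Jacquet module of some $\pi$, for a Levi subgroup in which $l$ is central. The triples $(j,\omega,l)$ lie in a finite set independent of $\chi$.

For a suitable $d$, the $d$-th power of \eqref{eigen} is $cs^\nu$ with $c=(q^{j/2}\omega)^d$. Multiply $T_i$ by all the resulting $T_i^d-ct^\nu$, and raise the product to the power $\operatorname{rank}\cC_P$. This operator vanishes at every $s$, hence is zero.
\end{proof}

We say that $\cW$ is \emph{adapted} to $(\bG,\Gamma)$ if the non-zero constants $c$ in Proposition \ref{eis} and Lemma \ref{hecke} can always be chosen in $\cW$. Thus $\C^*$ is adapted.

\begin{Thm}\label{mix}
Let $\cW$ be adapted, $\psi\in C_c(X)^U$, $g\in G_S$, and let $\bA\subset\bG$ be a $K$-split torus. Then $(m,\lambda)\mapsto T^m\psi(\Gamma a_\lambda g)$ is $\cW$-constructible on $\N^r\times X_*(\bA)$.
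\end{Thm}

\begin{proof}
By Lemma \ref{span} we may take $\psi\in E(\cC_P)$. By Lemmas \ref{hecke}, \ref{rec} and \ref{sum}, it suffices to show that $(\nu,\lambda)\mapsto E(t^\nu f)(a_\lambda g)$ is $\cW$-constructible for each $f\in\cC_P$.

By induction on $\dim\bA$, we may restrict $\lambda$ to a deep chamber, and then to a simple set $\lambda_0+\sum\N e_i$ inside it. Let $\bQ$ be the parabolic subgroup of the chamber, so that $X_*(\bA)\subset\Lambda_Q$. By \eqref{deep}, $\phi(a_\lambda g)=\phi_Q(a_\lambda g)$ on the chamber, for every $U$-invariant $\phi$. Put
$$\Phi(\lambda)=\sum_\nu\big(Et^\nu f\big)_Q(a_\lambda g)\,t^{-\nu}.$$
By Lemma \ref{const}, $\Phi$ is a finite sum of functions $\Phi_w$ with
$$\Phi_w(\lambda+e_i)=\delta_Q(a_{e_i})^{1/2}\,t^{-we_i}\,\Phi_w(\lambda).$$
So Lemma \ref{rec} applies to the shifts by the $e_i$, acting on the module generated by the $\Phi_w$. It expresses $\Phi(\lambda_0+\sum n_ie_i)$, with $\cW$-constructible coefficients, through finitely many values of $\Phi$ on the chamber. Each of these values is a series $e_{f,x}$. Proposition \ref{eis} and Lemma \ref{sum} finish the proof.
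\end{proof}

\section{Counting and equidistribution}\label{sec:count}

We return to the set-up of the introduction. Let $J=\prod J_v$ be a compact open subgroup preserving the norms, and let $(y_m)_{m\in\mathcal M}$ be as in Proposition \ref{cells}.

For $\psi\in C_c(X)^J$, the rule $\Omega\mapsto\int_X\theta_\Omega\psi\,d\mu_X$ defines a $J$-invariant measure on $Z_S$. Let $F_\psi$ be its density with respect to $\mu_Z$. It is constant on $J$-orbits. Let $\psi_J$ be the density of the $J$-invariant probability measure on $\Gamma\backslash\Gamma J$. Then
\begin{equation}\label{cellcount}
\#(\cL\cap yJ)=F_{\psi_J}(y)\,\mu_Z(yJ).
\end{equation}

\begin{Prop}\label{key}
If $\cW$ is adapted, then $m\mapsto F_\psi(y_m)$ is $\cW$-constructible.
\end{Prop}

\begin{proof}
Fix a sector, take $U\subset J$ as in Lemma \ref{wave}, and put $\theta=\theta_{zU}$. Since $zUb^m\subset zb^mJ$ and $\theta$ is $U$-invariant,
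\begin{align*}
\mu_Z(zU)\,F_\psi(zb^m)&=\int_X\theta_{zUb^m}\,\psi=\int_X\theta(x)\,\psi(xb^m)\,d\mu_X(x)\\
&=\sum_\lambda\theta(x_\lambda)\;T^m\psi(x_\lambda)\;\mu_X(x_\lambda U),
\end{align*}
with $x_\lambda$ as in Corollary \ref{param}. For each $m$ the sum is finite, because $T^m\psi$ has compact support. The three factors are $\cW$-constructible by Proposition \ref{theta}, Theorem \ref{mix} and Corollary \ref{param}. Now apply Lemma \ref{sum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rat}]
By \eqref{cellcount} and Propositions \ref{cells} and \ref{key}, the function $m\mapsto\#(\cL\cap y_mJ)$ is $\cW$-constructible for any adapted $\cW$, for instance $\C^*$. The conditions $\log_q\|y_m\|_v=n_v$ are semilinear in $(m,(n_v))$. They leave finitely many $m$ for each $(n_v)$, since the height is proper.

By Lemma \ref{sum}, the number of points of $\cL$ with these norms is $\cW$-constructible in $(n_v)$. It is supported in a translate of $\N^S$, because $\bZ$ is closed and does not contain $0$. So its generating series is rational. Summing over $\sum n_v\le n$ gives \eqref{exact}, with $\alpha_i\in\cW$.
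\end{proof}

For the remaining proofs of this section, assume (H), take $\cL=z_0\Gamma$, and choose $\mu_Z=\vol$ on $z_0G_S$. We keep only the sectors lying in $z_0G_S$.

\begin{proof}[Proof of Theorem \ref{trans}]
Choose $J$ fixing $\psi$. Unfolding gives $F_\psi(z_0g)=\int_Y\psi(yg)\,dy$. By \cite[\S4]{BO}, this tends to $\int_X\psi$ as $z_0g\to\infty$. The orbits $y_mJ$ are distinct, so $y_m\to\infty$ as $|m|\to\infty$. Proposition \ref{key} and Lemma \ref{decay} now give
$$F_\psi(y_m)-\int_X\psi=O(e^{-\kappa|m|}).$$
It remains to note that $\log\Ht(y_m)=O(1+|m|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eff}]
We may shrink $J$. Apply the last estimate to $\psi_J$. By \eqref{cellcount} and H\"older's inequality, the error is at most a constant times
$$\sum_{y_m\in B}e^{-\kappa|m|}\vol(y_mJ)\le\vol(B)^{1-\delta}\Big(\sum_me^{-\kappa|m|/\delta}\vol(y_mJ)\Big)^\delta .$$
The last series converges for small $\delta$, since $\vol(y_mJ)$ grows at most exponentially.
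\end{proof}

\begin{proof}[Proof of Corollary \ref{balls}]
By Proposition \ref{cells} and Lemma \ref{sum}, $\vol(B_{q^n})$ is $\cW_0$-constructible in $n$. Collecting the exponentials of largest modulus $q^a$ gives the stated expansion, with $a\in\mathbb Q$. Since the volume is non-decreasing in $n$, the $Q_j$ are all non-zero and have the same degree.

As $z_0G_S$ is not compact, some $\beta_i$ is non-trivial. It is then non-central, so $\delta_P(b_i)>1$. By Lemma \ref{wave} the volume of $zb_i^nU$ grows exponentially, while its height is $e^{O(n)}$. Hence $a>0$, and Theorem \ref{eff} gives the expansion of $N_{z_0\Gamma}(q^n)$.

By Theorem \ref{rat}, the difference of the two functions is eventually an exponential polynomial. If it is non-zero, let $q^{a'}$ be the largest modulus of its exponentials, and $b'$ the largest degree occurring with that modulus. After division by $n^{b'}q^{a'n}$ it is a non-zero trigonometric polynomial plus $o(1)$. The last assertion follows from Theorem \ref{rh}.
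\end{proof}

\section{Purity}\label{sec:pure}

Here $\cW$ is the group of Weil numbers. Let $\widetilde\bG$ be a product of groups $\operatorname{Res}_{L/K}{\bf GL}_n$. Let $\widetilde\Gamma$ be the intersection of $\widetilde\bG(K)$ with a compact open subgroup $U^S$ of $\widetilde\bG(\mathbb A^S)$, where $\mathbb A^S$ denotes the adeles away from $S$.

We use the theorem of L. Lafforgue \cite[VI.9, VII.5, VII.6]{La}. A cuspidal automorphic representation $\pi$ of $\mathrm{GL}_n(\mathbb A_L)$ with central character of finite order corresponds to a lisse $\ell$-adic sheaf on an open curve, pure of weight $0$, compatibly with the local Langlands correspondence at every place. By Deligne \cite[1.8.4, 3.3.4]{Del}, the Frobenius eigenvalues of a pure sheaf at the ramified places, and on its compactly supported cohomology, are Weil numbers. For such representations we deduce:
\begin{itemize}
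\item[(W1)] If $\rho$ is in the supercuspidal support of a local component of $\pi$, then its central character takes values in $\cW$. Indeed, this character corresponds to the determinant of a constituent of the local Weil group representation.
\item[(W2)] Let $\Sigma$ be a finite set of places containing the ramified ones. At each zero or pole of the partial $L$-function $L^\Sigma(u,\pi_1\times\pi_2^\vee)$, we have $q^u\in\cW$.
\end{itemize}

\begin{Prop}\label{adapt}
The group $\cW$ is adapted to $(\widetilde\bG,\widetilde\Gamma)$.
\end{Prop}

\begin{proof}
Let $\bP=\bM\bN$ be parabolic in $\widetilde\bG$. By strong approximation for $\bN$, the space $X_P$ is open and closed in $\bM(K)\bN(\mathbb A)\backslash\widetilde\bG(\mathbb A)/U^S$. Extension by zero is compatible with constant terms and with $E$.

So each $\pi$ in Lemma \ref{hecke} is the $S$-component of a cuspidal representation of $\bM(\mathbb A)$, which is a product of general linear groups. Its central character is trivial on the $a_\nu$, hence has finite order. Up to a half-integral power of $q$, the number $\omega$ in \eqref{eigen} is a product of values of the characters in (W1). Thus the constants of Lemma \ref{hecke} lie in $\cW\cup\{0\}$.

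In Proposition \ref{eis}, cancel the factors of $D$ which divide $De_{f,x}$. For $s$ in the region of convergence, $e_{f,x}(s)$ is the value at $x$ of the Eisenstein series of $f_s$. So each remaining binomial defines a polar divisor of this series. By Lemma \ref{span}, evaluation at $x$ is a finite sum of pairings with functions $Ef'$, with $f'$ cuspidal. By the constant term formula \cite[II.1.7]{MW}, the polar divisors are therefore among those of the standard intertwining operators.

Such an operator is a product of operators exchanging two adjacent blocks $\pi_1|\det|^{u_1}$ and $\pi_2|\det|^{u_2}$. Put $u=u_1-u_2$. By the Gindikin--Karpelevich formula, each factor is
$$\frac{L^\Sigma(u,\pi_1\times\pi_2^\vee)}{L^\Sigma(u+1,\pi_1\times\pi_2^\vee)}$$
times the product of the local operators at the places of a finite set $\Sigma$. At a pole of the quotient, $q^u\in\cW$ by (W2).

To treat a local operator, embed the two local components in representations induced from supercuspidal ones. The operator becomes the restriction of a product of operators attached to supercuspidal pairs $(\rho_1|\det|^u,\rho_2)$. Each of these is holomorphic unless $\rho_1|\det|^u\simeq\rho_2$ \cite{Ol}. In that case, comparing central characters and using (W1) gives $q^u\in\cW$.

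A power of $q^u$ is a non-constant monomial in $s$. Hence every polar divisor $cs^\beta=1$ has $c\in\cW$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rh}]
View $\bG$ as the derived group of such a $\widetilde\bG$. Shrinking $\Gamma$ and keeping $\cL$, we may assume $\Gamma=\bG(K)\cap\widetilde\Gamma$. Then $X$ is closed in $\widetilde X=\widetilde\Gamma\backslash\widetilde G_S$. So $\psi_J$ extends to a locally constant function $\widetilde\psi$ of compact support on $\widetilde X$.

In Lemma \ref{wave}, use a linear embedding of $\widetilde\bG$. This gives $U=\widetilde U\cap G_S$, where $\widetilde U$ is good and small enough to fix $\widetilde\psi$. Since $\widetilde U_{\bar N}=U_{\bar N}$, the function $T^m\psi_J$ is the restriction of $T^m\widetilde\psi$. By Proposition \ref{adapt}, the conclusion of Theorem \ref{mix} thus holds for $\psi_J$ and $U$ with the group $\cW$. This is the only use of adaptedness in the proof of Theorem \ref{rat}. Hence $\alpha_i\in\cW$.
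\end{proof}

\section{A non-symmetric example}\label{sec:ex}

Let $K=\mathbb F_q(t)$, $S=\{\infty\}$, $k=\mathbb F_q((t^{-1}))$ and $\Gamma=\mathrm{SL}_2(\mathbb F_q[t])$. Let ${\bf SL}_2$ act by substitution on binary forms of degree $q+1=2e$. The form
$$f=x^{q+1}-t\,x^qy-y^{q+1}$$
has distinct roots, so its orbit is closed and its stabilizer is finite.

\begin{Prop}
The series $\sum_{z\in f\Gamma}\Ht(z)^{-s}$ is not a rational function of $q^{-s}$.
\end{Prop}

\begin{proof}
Let $o$ be the standard vertex of the tree of $\mathrm{SL}_2(k)$. For $g\in\mathrm{GL}_2(k)$, put $h(go)=\log_q\|f\circ g\|-e\log_q|\det g|$. The series is a positive multiple of $F(u)=\sum_{w\in\Gamma o}u^{h(w)}\in\Z[[u]]$, where $u=q^{-s}$.

The polynomial $f(x,1)$ has exactly one root in $k$, namely the continued fraction
$$\xi=t+\xi^{-q}=[t;t^q,t^{q^2},\dots].$$
Its other $q$ roots have absolute value $q^{-1/q}$. By Gauss's lemma, $h$ is a sum of contributions of the $q+1$ linear factors of $f$. Orient the edges away from $o$. Outside a finite subtree, each contribution increases by $1/2$ along each edge, except that the contribution of $\xi$ decreases by $1/2$ along the ray $\mathcal R$ from $o$ to $\xi$. So $h$ increases by $e-1$ along the edges of $\mathcal R$, and by $e$ along the others.

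The quotient of the tree by $\Gamma$ is a half-line \cite[II.1.6]{Se2}. This gives each vertex a type $j\ge0$, and $\Gamma o$ is the set of vertices of type $0$. All neighbors of a vertex of type $0$ have type $1$. A vertex of type $1$ has $q$ neighbors of type $0$ and one of type $2$. Let $w_1,w_2,\dots$ be the vertices of type $0$ on $\mathcal R$. Their successive distances are twice the degrees of the partial quotients of $\xi$ \cite{Pa}, and so tend to infinity.

We compute $F$ modulo $p$, ignoring finitely many terms. Sort the vertices of type $0$ outside $\mathcal R$ by their parent $w'$ and their grandparent $w''$.
\begin{itemize}
\item If $w'\in\mathcal R$, then $w'$ is one of the two neighbors of some $w_i$ on $\mathcal R$. These vertices contribute $(q-1)(u+u^{2e-1})u^{h(w_i)}$.
\item If $w'\notin\mathcal R$ and $w''=w_i$, they contribute $(q-1)^2u^{2e}u^{h(w_i)}$.
\item In the remaining cases they come in groups of equal height. The groups have size $q$ if $w''$ has type $2$, and size $q(q-1)$ if $w''$ has type $0$.
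\end{itemize}
Adding the $w_i$ themselves, we find that, up to a polynomial,
$$F(u)\equiv(1-u)(1-u^q)\sum_iu^{h(w_i)}\pmod p .$$
This series has infinitely many non-zero coefficients and unbounded gaps between them. If $F$ were rational, its coefficients would be eventually periodic modulo $p$, by Fatou's lemma on integral power series. This is a contradiction.
\end{proof}

\begin{thebibliography}{DKM}

\bibitem[BO]{BO} Y. Benoist and H. Oh, \emph{Effective equidistribution of $S$-integral points on symmetric varieties}, Ann. Inst. Fourier 62 (2012). Numbering as in arXiv:0706.1621.

\bibitem[BO2]{BO2} Y. Benoist and H. Oh, \emph{Polar decomposition for $p$-adic symmetric spaces}, Int. Math. Res. Not. (2007).

\bibitem[BL]{BL} J. Bernstein and E. Lapid, \emph{On the meromorphic continuation of Eisenstein series}, J. Amer. Math. Soc. 37 (2024).

\bibitem[BZ]{BZ} J. Bernstein and A. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. ENS 10 (1977).

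\bibitem[BPP]{BPP} A. Broise-Alamichel, J. Parkkonen and F. Paulin, \emph{Equidistribution and counting under equilibrium states in negative curvature and trees}, Progr. Math. 329, 2019.

\bibitem[Ca]{Ca} W. Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes, 1995.

\bibitem[CL]{CL} S. Chen and J. Liu, \emph{Counting integral points in homogeneous spaces over function fields}, arXiv:2510.06983.

\bibitem[DKM]{DKM} A. Deitmar, M.-H. Kang and R. McCallum, \emph{Building lattices and zeta functions}, arXiv:1412.3327.

\bibitem[Del]{Del} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[Den]{Den} J. Denef, \emph{On the evaluation of certain $p$-adic integrals}, S\'eminaire de th\'eorie des nombres, Paris 1983--84, Progr. Math. 59, 1985.

\bibitem[DRS]{DRS} W. Duke, Z. Rudnick and P. Sarnak, \emph{Density of integer points on affine homogeneous varieties}, Duke Math. J. 71 (1993).

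\bibitem[ES]{ES} S. Eilenberg and M.-P. Sch\"utzenberger, \emph{Rational sets in commutative monoids}, J. Algebra 13 (1969).

\bibitem[EM]{EM} A. Eskin and C. McMullen, \emph{Mixing, counting, and equidistribution in Lie groups}, Duke Math. J. 71 (1993).

\bibitem[GLR]{GLR} D. Gaitsgory, V. Lafforgue and S. Raskin, \emph{Tempered vs generic automorphic functions and the canonical filtration on automorphic functions}, arXiv:2603.26925.

\bibitem[GS]{GS} S. Ginsburg and E. Spanier, \emph{Semigroups, Presburger formulas, and languages}, Pacific J. Math. 16 (1966).

\bibitem[Ha1]{Ha1} G. Harder, \emph{Minkowskische Reduktionstheorie \"uber Funktionenk\"orpern}, Invent. Math. 7 (1969).

\bibitem[Ha2]{Ha2} G. Harder, \emph{Chevalley groups over function fields and automorphic forms}, Ann. of Math. 100 (1974).

\bibitem[HW]{HW} A. Helminck and S. P. Wang, \emph{On rationality properties of involutions of reductive groups}, Adv. Math. 99 (1993).

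\bibitem[HK]{HK} S. Hong and S. Kwon, \emph{Vertex volumes, lattice-minima tails, and height zeta functions for the standard arithmetic quotient of $\mathrm{PGL}_d$}, arXiv:2607.28433.

\bibitem[HP]{HP} T. Horesh and F. Paulin, \emph{Effective equidistribution of lattice points in positive characteristic}, arXiv:2001.01534; \emph{Joint effective equidistribution of partial lattices in positive characteristic}, arXiv:2404.04368.

\bibitem[La]{La} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).

\bibitem[MW]{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. 113, 1995.

\bibitem[Mo]{Mo} L. Morris, \emph{Eisenstein series for reductive groups over global function fields I}, Canad. J. Math. 34 (1982).

\bibitem[Ol]{Ol} G. Olshanskii, \emph{Intertwining operators and complementary series in the class of representations induced from parabolic subgroups of the general linear group over a locally compact division algebra}, Math. USSR Sb. 22 (1974).

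\bibitem[Pa]{Pa} F. Paulin, \emph{Groupe modulaire, fractions continues et approximation diophantienne en caract\'eristique $p$}, Geom. Dedicata 95 (2002).

\bibitem[Se1]{Se1} J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.

\bibitem[Se2]{Se2} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem[Sp]{Sp} T. A. Springer, \emph{Reduction theory over global fields}, Proc. Indian Acad. Sci. Math. Sci. 104 (1994).

\end{thebibliography}

\end{document}
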